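\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\title{Pfister numbers and generic splitting varieties in bad characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Result}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\numberwithin{equation}{section}

\begin{document}

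\begin{abstract}
We prove that over a field of characteristic $2$ the number of $n$-fold Pfister forms needed to express a quadratic form in $I^n_q$ is bounded in terms of its dimension alone. This settles the finiteness problem for Pfister numbers in characteristic $2$, for every $n$. The bound is explicit and exponential. Exponential growth does occur for each $n\geq 3$, and for $n=3$ the bound is sharp up to a constant factor. The proof rests on a descent theorem in any characteristic $p$: if a differential form defined over $K^p(b_1,\ldots,b_s)$ is trivial in the Milne--Kato cohomology of $K$, then it has a trivialization defined over $K^p(b_1,\ldots,b_s)$. The same theorem provides a generic splitting variety for every Milne--Kato cohomology class of every degree.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The Pfister number of a quadratic form counts the Pfister forms needed to build it. In this paper we ask whether that count is bounded by a function of the dimension of the form, and we answer the question in characteristic $2$. On the way we solve a companion problem, the existence of generic splitting varieties, for $p$-primary cohomology in characteristic $p$. Our reference for quadratic forms is \cite{EKM}.

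Let $I_q(F)$ be the Witt group of nondegenerate quadratic forms of even dimension over a field $F$. For $n\geq 2$ let $I^n_q(F)$ be the subgroup generated by the $n$-fold quadratic Pfister forms. When $\chr(F)\neq 2$ this is the $n$-th power $I^n(F)$ of the fundamental ideal. The \emph{$n$-Pfister number} of $q\in I^n_q(F)$ is the least $N$ for which $q=\pm\pi_1\pm\cdots\pm\pi_N$ with $n$-fold Pfister forms $\pi_i$. For a field $k$ and an even integer $d$ put
\[
\Pf_k(n,d)=\sup\{\text{$n$-Pfister number of $q$}\ :\ F\supset k,\ q\in I^n_q(F),\ \dim q=d\}.
\]
Brosnan, Reichstein and Vistoli introduced these numbers in \cite{BRV}, working with $\chr(k)\ne 2$. The known bounds are the following.
\begin{itemize}
\item[-] $\Pf_k(2,d)$ grows linearly with $d$; see \cite{BRV} and \cite{PST}.
\item[-] If $\chr(k)\neq 2$ then, by \cite{BRV},
\[
\frac{2^{(d+4)/4}-d-2}{7}\leq \Pf_k(3,d)<\infty .
\]
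Their proof of finiteness yields no explicit bound. In characteristic $2$ a recursive upper bound for $n=3$ is given in \cite{LM}.
\item[-] For $n\geq 4$ the finiteness of $\Pf_k(n,d)$ is left as an open problem in \cite{BRV}; see also \cite{Kr} and \cite{BG}. There are bounds for small $d$, and bounds over special fields such as rigid fields \cite{Lo}. We know of no published bound for general $d$ that holds over all fields of a given characteristic.
\end{itemize}

\begin{main}[Theorem \ref{upper}]
Let $k$ be a field of characteristic $2$, let $n\geq 3$ and $m\geq 1$, and put $h=\lceil m/2\rceil$. Then
\[
\Pf_k(n,2m)\leq \min\{\,2^m,\ 2^{h+1}(h+1)^{n-3}\,\}.
\]
In particular all Pfister numbers are finite in characteristic $2$.
\end{main}

No hypothesis is made on the field over which the form is defined, and no extension of scalars is needed. Theorem \ref{lower} gives an exponential lower bound for each $n\geq 3$. For $n=3$ the two bounds have the same order of magnitude.

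\begin{maincor}[Corollary \ref{three}]
If $\chr(k)=2$ and $m\geq 2$ then
\[
\frac{2^{m/2}-m-1}{3}<\Pf_k(3,2m)\leq 2^{\lceil m/2\rceil}+2^{\lfloor m/2\rfloor}-m-2 .
\]
\end{maincor}

A \emph{generic splitting variety} for a cohomology class $\alpha$ over $F$ is an $F$-variety $X$ such that, for every field $L\supset F$, one has $\alpha_L=0$ if and only if $X(L)\neq\emptyset$. For Brauer classes these are the Severi--Brauer varieties. Krashen \cite{Kr} discusses the existence problem and solves it in degree $2$ for coefficients of multiplicative type. In higher degree the standard examples concern a single symbol. They are the Pfister quadrics, the Merkurjev--Suslin varieties and, up to extensions of degree prime to $p$, Rost's norm varieties \cite{SJ}. In characteristic $p$ the part of $\HH^{n+1}(F,\mu_p^{\otimes n})$ is played by the Milne--Kato group $\HH^{n+1}_p(F)$, and there we can treat every class.

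\begin{mainthm}[Theorem \ref{generic}]
Let $\chr(F)=p$ and $n\geq 1$. Every class in $\HH^{n+1}_p(F)$ has a generic splitting variety. It can be chosen smooth, affine, and isomorphic to an affine space over $\overline F$.
\end{mainthm}

Corollary \ref{primary} extends the existence statement to coefficients modulo $p^r$.

\begin{remark}
We do not prove that $\Pf_k(n,d)$ is finite when $\chr(k)\ne 2$. Our results do have one consequence in characteristic $0$. Pfister numbers are uniformly bounded over complete discretely valued fields of residue characteristic $2$ and given absolute ramification index, whatever the residue field (Corollary \ref{dyadic}).
\end{remark}

\section{Brauer classes, methods and outline}\label{s2}

The case of Brauer classes shows what to expect. It is classical, going back to Hochschild \cite{Ho}, and will not be used later. We will use Jacobson's formula: if $\delta$ is a derivation of a commutative ring of characteristic $p$, and $g$ is an element acting by multiplication, then
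\begin{equation}\label{jac}
(\delta+g)^p=\delta^p+g^p+\delta^{p-1}(g).
\end{equation}
Throughout, $[s]=\{1,\ldots,s\}$, $\Lambda_s=\{0,\ldots,p-1\}^s$, and $b^e=b_1^{e_1}\cdots b_s^{e_s}$ for $e\in\Lambda_s$.

Let $b_1,\ldots,b_s\in F$ be $p$-independent and let $D=\bigotimes_{i=1}^s[a_i,b_i)$. This algebra is generated by the maximal subfield $R=F(t_1,\ldots,t_s)$, where $t_i^p=b_i$, and by commuting elements $\theta_i$. These satisfy $\theta_i^p-\theta_i=a_i$ and induce the derivations $t_i\,\partial/\partial t_i$ of $R$. The algebra $D$ splits exactly when the action of $R$ on itself extends to $D$. In such an action $\theta_i$ must be $t_i\,\partial/\partial t_i+g_i$ with $g_i\in R$. These operators commute when $\sum g_i\,dt_i/t_i$ is closed, that is, when $g_i=z_i+\sum_e e_ix_et^e$ with $z_i,x_e\in F$. By \eqref{jac}, $D$ therefore splits if and only if the system
\begin{equation}\label{brauer}
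a_i=z_i^p-z_i+\sum_{e\in\Lambda_s}e_i\,b^ex_e^p\qquad(1\leq i\leq s)
\end{equation}
has a solution in $F$.

In higher degree there is no algebra to work with. A form $\omega$ is trivial in $\HH^{n+1}_p(F)$ when it is congruent to some $\wp(\eta)$ modulo exact forms, and $\eta$ may involve arbitrarily many elements of a differential basis of $F$. The difficulty is to remove from $\eta$ all those which do not occur in $\omega$.

\medskip
\noindent{\bf Methods and outline.} We take our starting point from McKinnie's work on the essential dimension of generic symbols \cite{M}, which builds on Babic and Chernousov \cite{BC}. There an unknown small field of definition inside $K$ is replaced by a member of a chain
\[
K^p\subset K^p(b_1)\subset K^p(b_1,b_2)\subset\cdots
\]
attached to a differential basis. Forms are expanded in the monomials $b^e$, and the basis elements are removed one at a time. McKinnie uses this to show that certain classes cannot descend far along the chain. We use it to show that a trivialization descends as far as the form it trivializes.

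This is done in \S\ref{s3}. The step that removes a term, Proposition \ref{lead}, is a version of the lemma by which Kato proved the surjectivity of the differential symbol (\cite{K1}; see \cite{CT} and \cite[Ch.~9]{GS}). That lemma is usually stated for the lexicographic order. We need an order compatible with the chain, so we include a proof. In \S\ref{s4} we derive the analogue of \eqref{brauer} in every degree. The upper bounds on Pfister numbers are in \S\ref{s5}. The lower bounds in \S\ref{s6} combine the parameter count of \cite{BRV} with the residue maps used in \cite{M}.

\section{Differential bases and descent}\label{s3}

Let $K$ be a field of characteristic $p$ and write $\dlog x=dx/x$. There is a well defined additive map $\wp:\Omega^n_K\to\Omega^n_K/d\Omega^{n-1}_K$ with
\[
\wp(a\dlog x_1\wedge\cdots\wedge\dlog x_n)=(a^p-a)\dlog x_1\wedge\cdots\wedge\dlog x_n .
\]
Its cokernel is $\HH^{n+1}_p(K)$; see \cite{K1}, \cite{I1}. A form is \emph{logarithmic} if it is a sum of forms $\dlog x_1\wedge\cdots\wedge\dlog x_n$. Logarithmic forms are closed and are killed by $\wp$.

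Fix $p$-independent elements $b_1,\ldots,b_r\in K$, that is, part of a differential basis. Put $\omega_i=\dlog b_i$, and $\omega_I=\omega_{i_1}\wedge\cdots\wedge\omega_{i_n}$ for $I=\{i_1<\cdots<i_n\}$. For $0\leq j\leq r$ set
\[
K_j=K^p(b_1,\ldots,b_j),\qquad \Omega^n_{(j)}=\bigoplus_{I\subset[j],\ |I|=n}K_j\,\omega_I\ \subset\ \Omega^n_K .
\]
Thus $\Omega^n_{(j)}$ is the image of $\Omega^n_{K_j}\to\Omega^n_K$. Any finite set of forms lies in $\Omega^\bullet_{(r)}$ once the list $b_1,\ldots,b_r$ has been suitably lengthened.

For $\theta\in\Omega^n_{(r)}$ let $\theta_I$ be the coefficient of $\omega_I$, and put $\Phi(\theta)=\sum\theta_I^p\omega_I$. Then $\Phi(\theta)$ is closed and $\Phi(\theta)-\theta$ represents $\wp(\theta)$. Let $\delta_i=b_i\,\partial/\partial b_i$, a derivation of $K_r$ with $\delta_i^p=\delta_i$. Let $\rho:K_r\to K^p$ take an element to its constant coefficient in the $K^p$-basis $\{b^e\}$.

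\begin{lemma}\label{basic}
\begin{enumerate}
\item A form $\theta\in\Omega^n_{(j)}$ is exact in $\Omega^\bullet_K$ if and only if it is closed and $\rho(\theta_I)=0$ for all $I$. In that case $\theta\in d\Omega^{n-1}_{(j)}$.
\item If $\theta\in\Omega^n_{(r)}$ is closed and $\theta_I=0$ for all $I\not\subset[j]$, then $\theta\in\Omega^n_{(j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complex $\Omega^\bullet_{(j)}$ is the direct sum over $e\in\Lambda_j$ of the subcomplexes $\bigoplus_IK^pb^e\omega_I$. On the summand indexed by $e$, the differential is exterior multiplication by $\sum e_i\omega_i$. So the differential is zero for $e=0$, and the summand is acyclic for $e\neq 0$. Hence $d\Omega^{n-1}_{(j)}$ consists of the closed forms whose coefficients are killed by $\rho$. If $\theta$ is exact in $\Omega^\bullet_K$, lengthen the list so that a primitive lies in $\Omega^{n-1}_{(r)}$, and apply this description first for $r$ and then for $j$.

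(2) For $I\subset[j]$ and $i>j$, the coefficient of $\omega_i\wedge\omega_I$ in $d\theta$ is $\delta_i(\theta_I)$. All of these vanish, so $\theta_I\in K_j$.
\end{proof}

Let $\lambda_j:K_j\to K_{j-1}$ take an element to its constant coefficient in the $K_{j-1}$-basis $1,b_j,\ldots,b_j^{p-1}$. The next lemma is the one-variable case of Cartier's criterion for logarithmic derivatives.

\begin{lemma}\label{one}
If $v\in K_j$ and $\lambda_j(v)=v^p$, then $v=\delta_j(x)/x$ for some $x\in K_j^\times$.
\end{lemma}

\begin{proof}
Consider the operator $T=\delta_j-v$ on $K_j$. Since $\delta_j^{p-1}(v)=v-\lambda_j(v)$, formula \eqref{jac} gives
\[
T^p=\delta_j-v^p-v+\lambda_j(v)=T.
\]
Thus $\prod_{i=0}^{p-1}(T-i)=0$, and $Ty=iy$ for some $i$ and some $y\neq 0$. Take $x=yb_j^{-i}$.
\end{proof}

Order the subsets of $[r]$ by declaring
\[
I<J\quad\text{if}\quad\sum_{i\in I}2^i<\sum_{j\in J}2^j .
\]
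For every $j$ the subsets of $[j]$ form an initial segment. The \emph{leading term} of a nonzero $\theta\in\Omega^n_{(r)}$ is $\theta_J\omega_J$, where $J$ is the largest index with $\theta_J\ne 0$.

\begin{proposition}\label{lead}
Assume that every element of $K$ is a $(p-1)$-th power. Let $\theta\in\Omega^n_{(r)}$ be a nonzero closed form whose leading term $u\,\omega_J$ satisfies $\rho(u)=u^p$. Then some logarithmic form in $\Omega^n_{(r)}$ has leading term $u\,\omega_J$.
\end{proposition}

\begin{proof}
We prove by induction on $n\geq 0$ that
\begin{equation}\label{factor}
u=\gamma\prod_{j\in J}\frac{\delta_j(x_j)}{x_j}\qquad\text{for some }\gamma\in\F_p^\times,\ x_j\in K_j^\times .
\end{equation}
This suffices. Indeed $\dlog x_j=\sum_{i\leq j}(\delta_i(x_j)/x_j)\,\omega_i$, so $\gamma\bigwedge_{j\in J}\dlog x_j$ has leading term $u\,\omega_J$.

If $n=0$ then $du=0$, so $u=\rho(u)=u^p$ and $u\in\F_p^\times$.

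Let $n>0$, and put $j=\max J$ and $\lambda=\lambda_j$. Every index occurring in $\theta$ is a subset of $[j]$, so $\theta\in\Omega^n_{(j)}$ by Lemma \ref{basic}(2). Write $\theta=\theta'+\zeta\wedge\omega_j$, where $\theta'$ and $\zeta$ do not involve $\omega_j$. The leading term of $\zeta$ is $u\,\omega_{J\setminus\{j\}}$.

Applying $\lambda$ to coefficients projects $\Omega^\bullet_{(j)}$ onto the summands with $e_j=0$, and so commutes with $d$. Therefore
\[
d(\lambda\theta')+d(\lambda\zeta)\wedge\omega_j=0 .
\]
Both $\lambda\theta'$ and $\lambda\zeta$ lie in $\Omega^\bullet_{(j-1)}$, so it follows that $\lambda\zeta$ is closed.

We have $\rho(\lambda(u))=\rho(u)=u^p\neq 0$, and in particular $\lambda(u)\ne 0$. Choose $c\in K^\times$ with $c^{p-1}=\lambda(u)/u^p$. Then $c=c^p/c^{p-1}$ lies in $K_{j-1}$. The element $v=cu$ satisfies $\lambda(v)=c\lambda(u)=v^p$. By Lemma \ref{one}, $v=\delta_j(x_j)/x_j$ for some $x_j\in K_j^\times$.

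The $(n-1)$-form $v^{-p}\lambda\zeta$ is closed. Its leading index is $J\setminus\{j\}$, and its leading coefficient is $\lambda(u)/v^p=c^{-1}$. Moreover
\[
\rho(c^{-1})=\rho(\lambda(u))/v^p=u^p/v^p=(c^{-1})^p .
\]
By induction $c^{-1}$ has an expression \eqref{factor} indexed by $J\setminus\{j\}$. Multiplying it by $v$ gives \eqref{factor} for $u=c^{-1}v$.
\end{proof}

\begin{theorem}\label{descent}
Let $K$ be any field of characteristic $p$, let $b_1,\ldots,b_s\in K$ be $p$-independent, and let $n\geq 1$. If $\omega\in\Omega^n_{(s)}$ is trivial in $\HH^{n+1}_p(K)$, then
\begin{equation}\label{triv}
\omega=\Phi(\eta)-\eta+d\xi\qquad\text{for some }\eta\in\Omega^n_{(s)},\ \xi\in\Omega^{n-1}_{(s)} .
\end{equation}
\end{theorem}

\begin{proof}
{\it Case 1: every element of $K$ is a $(p-1)$-th power.} Lengthen the list to $b_1,\ldots,b_r$ so that $\omega\equiv\wp(\eta)$ modulo exact forms for some $\eta\in\Omega^n_{(r)}$. Put $\theta=\omega+\eta$. Then $\theta-\Phi(\eta)$ is exact. By Lemma \ref{basic}(1), $\theta$ is closed and $\rho(\theta_I)=\eta_I^p$ for all $I$.

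Suppose that $\theta\neq 0$ and that its leading index $J$ is not a subset of $[s]$. Then $\theta_J=\eta_J$, because $\omega\in\Omega^n_{(s)}$. So $\rho(\theta_J)=\theta_J^p$, and Proposition \ref{lead} gives a logarithmic form in $\Omega^n_{(r)}$ with the same leading term as $\theta$. Subtract it from $\eta$. This does not change $\wp(\eta)$, and it either makes $\theta$ zero or lowers its leading index.

After finitely many such steps, $\theta$ is zero or has its leading index contained in $[s]$. The subsets of $[s]$ form an initial segment, so $\theta\in\Omega^n_{(s)}$ by Lemma \ref{basic}(2). Hence $\eta=\theta-\omega\in\Omega^n_{(s)}$, and Lemma \ref{basic}(1) provides $\xi$.

\smallskip
{\it Case 2: $K$ is arbitrary.} Let $\widetilde K$ be the fixed field, in a separable closure, of a Sylow pro-$p$ subgroup of the absolute Galois group of $K$. It has no nontrivial extension of degree less than $p$, so each of its elements is a $(p-1)$-th power. It is separable over $K$, so the $b_i$ remain $p$-independent. By Case 1, \eqref{triv} has a solution over $\widetilde K$, and hence over a finite subextension $K'/K$. The degree $[K':K]$ is prime to $p$.

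The trace of $K'/K$ satisfies $\mathrm{Tr}(c^pb^e)=\mathrm{Tr}(c)^pb^e$ for $c\in K'$. Applied to coefficients, it therefore maps the complex $\Omega^\bullet_{(s)}$ of $K'$ to that of $K$, and it commutes with $\Phi$ and $d$. Take the trace of \eqref{triv} and divide by $[K':K]\in\F_p^\times$.
\end{proof}

\section{Generic splitting varieties}\label{s4}

A generic splitting variety must also account for extensions in which the $b_i$ become $p$-dependent. So from now on $b=(b_1,\ldots,b_s)$ is an arbitrary list of nonzero elements of a field $L$ of characteristic $p$.

Let $V=\F_p^s$ with standard basis $\epsilon_1,\ldots,\epsilon_s$, and identify $e\in\Lambda_s$ with $\sum e_i\epsilon_i\in V$. For $I\subset[s]$ write $\epsilon_I=\bigwedge_{i\in I}\epsilon_i$ and $\dlog b_I=\bigwedge_{i\in I}\dlog b_i$. For $a=\sum a_I\epsilon_I\in L\otimes\bigwedge^nV$ put $a^{(p)}=\sum a_I^p\epsilon_I$ and
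\[
[a,b)=\sum_{|I|=n}a_I\dlog b_I\ \in\ \HH^{n+1}_p(L).
\]
Every class has this shape. For a sum of $\ell$ symbols one can take $s=\ell n$.

\begin{theorem}\label{criterion}
Let $n\geq 1$. Then $[a,b)=0$ if and only if there are $z\in L\otimes\bigwedge^nV$ and $x_{e,J}\in L$ such that
\begin{equation}\label{system}
a=z^{(p)}-z+\sum_{0\neq e\in\Lambda_s}\ \sum_{|J|=n-1}b^ex_{e,J}^p\ e\wedge\epsilon_J .
\end{equation}
\end{theorem}

\begin{proof}
Suppose \eqref{system} holds. The term $z^{(p)}-z$ contributes an element of the image of $\wp$. The term indexed by $(e,J)$ contributes the exact form $d(b^ex_{e,J}^p\dlog b_J)$. So $[a,b)=0$.

For the converse let
\[
R=L[t_1,\ldots,t_s]/(t_1^p-b_1,\ldots,t_s^p-b_s).
\]
Identify $\Omega^\bullet_{R/L}$ with $R\otimes\bigwedge^\bullet V$ by $\dlog t_i=\epsilon_i$. Then $d(t^e\xi)=t^e\,e\wedge\xi$ for $\xi\in L\otimes\bigwedge^\bullet V$. Define an additive endomorphism $P$ of $\Omega^n_{R/L}$ by
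\[
P\Big(\sum f_I\epsilon_I\Big)=\sum(f_I^p-f_I)\epsilon_I .
\]

The map $\phi:R\to L$, $f\mapsto f^p$, is a ring homomorphism. Its image is the field $M=L^p(b_1,\ldots,b_s)$, and it carries $L$ onto $L^p$. Let $\mathfrak m$ be its kernel. Then $\phi$ induces a surjection of complexes $\Omega^\bullet_{R/L}\to\Omega^\bullet_{M/L^p}$. Its kernel in degree $n$ is
\begin{equation}\label{kernel}
\mathfrak m\,\Omega^n_{R/L}+d\mathfrak m\wedge\Omega^{n-1}_{R/L}\ \subset\ \mathfrak m\,\Omega^n_{R/L}+d\Omega^{n-1}_{R/L}.
\end{equation}
Choose a $p$-basis of $M$ over $L^p$, say with $j$ elements, and use it as the list of \S\ref{s3}. Comparing bases, we see that $\Omega^\bullet_{M/L^p}$ maps isomorphically onto $\Omega^\bullet_{(j)}\subset\Omega^\bullet_L$. We denote the resulting surjection $\Omega^\bullet_{R/L}\to\Omega^\bullet_{(j)}$ by $\phi$ as well. It satisfies $\phi(f\epsilon_I)=f^p\dlog b_I$, so $\phi(P\eta)$ represents $\wp(\phi(\eta))$.

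The form $\phi(a)=\sum a_I^p\dlog b_I$ has class $[a,b)=0$. By Theorem \ref{descent} there is $\eta\in\Omega^n_{R/L}$ for which $\phi(a-P\eta)$ is exact. By Lemma \ref{basic}(1) there is then $\xi\in\Omega^{n-1}_{R/L}$ with $\phi(a-P\eta-d\xi)=0$. Elements of $\mathfrak m$ have $p$-th power zero, so $P$ acts as $-1$ on $\mathfrak m\,\Omega^n_{R/L}$. In view of \eqref{kernel} we may change $\eta$ and $\xi$ to arrange that
\[
a=P\eta+d\xi .
\]
Write $\eta=\sum t^e\eta_e$ and $\xi=\sum t^e\xi_e$, with $e\in\Lambda_s$ and $\eta_e,\xi_e\in L\otimes\bigwedge^\bullet V$. The equation reads
\[
a=\sum_eb^e\eta_e^{(p)}+\sum_et^e\,(e\wedge\xi_e-\eta_e).
\]
For $e\neq 0$ the coefficient of $t^e$ gives $\eta_e=e\wedge\xi_e$. The coefficient of $t^0$ is then \eqref{system}, with $z=\eta_0$ and $\xi_e=\sum_Jx_{e,J}\epsilon_J$.
\end{proof}

Some of the unknowns in \eqref{system} are redundant. For $e\ne0$ let $i(e)$ be the first index with $e_i\neq 0$. The vectors $e\wedge\epsilon_J$ with $i(e)\notin J$ form an $\F_p$-basis of $e\wedge\bigwedge^{n-1}V$. Since $x\mapsto x^p$ is $\F_p$-linear, we may discard the other $x_{e,J}$ without affecting solvability. If $A$ is a commutative $\F_p$-algebra, $a_I\in A$ and $b_i\in A^\times$, let $X(a,b)$ be the affine $A$-scheme defined by \eqref{system} in the remaining unknowns.

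\begin{theorem}\label{generic}
The scheme $X(a,b)$ is smooth over $A$, and its geometric fibres are affine spaces of dimension $(p^s-1)\binom{s-1}{n-1}$. For a homomorphism from $A$ to a field $L$, the fibre has an $L$-point if and only if $[a,b)=0$ in $\HH^{n+1}_p(L)$. In particular every class in $\HH^{n+1}_p(F)$ has a generic splitting variety.
\end{theorem}

\begin{proof}
The assertion about points is Theorem \ref{criterion}. The Jacobian of \eqref{system} with respect to $z$ is $-1$. So $X(a,b)$ is \'etale over the affine space with coordinates $x_{e,J}$, which has the stated dimension.

Over an algebraically closed field put $l(x)=\sum(b^e)^{1/p}x_{e,J}\,e\wedge\epsilon_J$. The terms with $e=\epsilon_i$ show that the linear map $l$ is surjective. In terms of $w=z+l(x)$ the equations become
\[
z=w^{(p)}-a,\qquad l(x)=w-w^{(p)}+a .
\]
So the fibre is isomorphic to the product of $\ker l$ and the affine space with coordinate $w$.
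\end{proof}

\begin{remark}
For $n=1$ the system is \eqref{brauer}. For $p=2$ and $s=n$ it defines an affine part of the quadric of a Pfister neighbour. In general $X(a,b)$ is a torsor under the commutative unipotent group $X(0,b)$.
\end{remark}

We recall Kato's groups modulo $p^r$; see \cite{K1} and \cite{I2}. The group $\HH^{n+1}_{p^r}(L)$ is a quotient of $W_r(L)\otimes(L^\times)^{\otimes n}$. Write $\mathsf F$ and $\mathsf V$ for the Frobenius and Verschiebung of Witt vectors, and $[c]$ for the Teichm\"uller lift. The relations are the tensors $w\otimes c_1\otimes\cdots\otimes c_n$ in which two of the $c_i$ agree, or $w\in(\mathsf F-1)W_r(L)$, or $w=\mathsf V^i[c_1]$. There is an exact sequence
\[
0\to\HH^{n+1}_{p^{r-1}}(L)\xrightarrow{\ \mathsf V\ }\HH^{n+1}_{p^r}(L)\to\HH^{n+1}_p(L)\to 0 .
\]

\begin{corollary}\label{primary}
For every $\alpha\in\HH^{n+1}_{p^r}(F)$ there is an affine $F$-scheme $Y$ of finite type, possibly reducible, such that for all fields $L\supset F$ one has $\alpha_L=0$ if and only if $Y(L)\neq\emptyset$.
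\end{corollary}

\begin{proof}
We use induction on $r$, and allow $\alpha$ to be a formal sum $\sum w_I\otimes b_I$ with $w_I\in W_r(A)$ and $b_i\in A^\times$. Here $A$ is a finitely generated $F$-algebra, $Y$ is to be an $A$-scheme, and $L$ ranges over fields with a map from $A$. The case $r=1$ is Theorem \ref{generic}.

Let $a_I$ be the first component of $w_I$. If $\alpha_L=0$ then $[a,b)_L=0$, so we may replace $\operatorname{Spec}A$ by $X(a,b)$. Divide it into finitely many affine locally closed pieces, on each of which every $x_{e,J}$ is either zero or a unit. It suffices to treat one piece and take a disjoint union. There \eqref{system} lifts to an equation in $W_r(A)\otimes\bigwedge^n\Z^s$,
\[
\sum_I w_I\epsilon_I=\sum_I(\mathsf F-1)[z_I]\,\epsilon_I+\sum_{e,J}[b^ex_{e,J}^p]\,e\wedge\epsilon_J+\mathsf Vw' .
\]
The first sum contributes nothing to $\alpha_L$. If $x=x_{e,J}$ is a unit and $c=b^ex^p$, then in $\HH^{n+1}_{p^r}(L)$
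\[
[c]\otimes b^e\otimes b_J=-p[c]\otimes x\otimes b_J=-\mathsf V[c^p]\otimes x\otimes b_J .
\]
Thus $\alpha_L=\mathsf V\alpha'_L$ for a formal sum $\alpha'$ of level $r-1$ which does not depend on $L$. Since $\mathsf V$ is injective, the scheme attached to $\alpha'$ serves for $\alpha$.
\end{proof}

\section{Upper bounds on Pfister numbers}\label{s5}

Let $\chr(F)=2$. Write $[1,a]$ for the quadratic form $X^2+XY+aY^2$ and $\pf{b}$ for the bilinear form $\langle 1,b\rangle$. The $n$-fold quadratic Pfister forms are the products $\pf{b_1}\cdots\pf{b_{n-1}}[1,a]$. The group $I_q(F)$ is a module over the bilinear Witt ring $W(F)$, in which $2=0$. We use the following standard facts \cite{EKM}.
\begin{itemize}
\item[-] A nondegenerate form of dimension $2m$ is isometric to $b_1[1,a_1]\perp\cdots\perp b_m[1,a_m]$ for some $a_i\in F$ and $b_i\in F^\times$.
\item[-] The map $F\to I_q(F)$, $a\mapsto[1,a]$, is additive and kills every $z^2+z$.
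\item[-] $\pf{c}[1,cx^2]=0$ for $c\in F^\times$ and $x\in F$.
\end{itemize}
We also use Kato's theorem \cite{K2}, with the convention $I^1_q=I_q$. For each $n\geq 1$ there is a surjective homomorphism $\kappa_n:I^n_q(F)\to\HH^n_2(F)$ with kernel $I^{n+1}_q(F)$ such that
\[
\kappa_n\big(\pf{b_1}\cdots\pf{b_{n-1}}[1,a]\big)=a\dlog b_1\wedge\cdots\wedge\dlog b_{n-1}.
\]
The map $\kappa_1$ is the Arf invariant and $\kappa_2$ is the Clifford invariant.

Fix $b_1,\ldots,b_m\in F^\times$. For $I\subset[m]$ put $y_I=\prod_{i\in I}\pf{b_i}$ and $b^I=\prod_{i\in I}b_i$. In $W(F)$ we have $\pf{b_i}^2=0$ and $\langle b_i\rangle=1+\pf{b_i}$. Hence
\begin{equation}\label{expand}
\langle b^T\rangle=\sum_{S\subset T}y_S,\qquad\text{and}\qquad y_Sy_J=0\ \text{ if }S\cap J\neq\emptyset .
\end{equation}
Choose a partition $[m]=A\sqcup B$ with $|A|=\lceil m/2\rceil$, and set
\[
\I_r=\{I\subset[m]\ :\ |I\cap A|\leq r\ \text{ or }\ |I\cap B|\leq r\}.
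\]
These families increase with $r$, and each is closed under taking subsets.

\begin{proposition}\label{normal}
Let $n\geq 3$, and suppose that $q=b_1[1,a_1]\perp\cdots\perp b_m[1,a_m]$ lies in $I^n_q(F)$. Then there are $c_I\in F$ such that, in $I_q(F)$,
\[
q=\sum_{I\in\I_{n-3},\ |I|\geq n-1}y_I\,[1,c_I].
\]
\end{proposition}

\begin{proof}
We show by induction on $r$, for $1\leq r\leq n-1$, that $q$ has an expression
\begin{equation}\label{stage}
q=\sum_I y_I[1,c_I],\qquad\text{summed over $I\in\I_{\max(r-2,0)}$ with $|I|\geq r$.}
\end{equation}
We have $q=[1,\sum a_i]+\sum\pf{b_i}[1,a_i]$. The first summand is zero because the Arf invariant of $q$ vanishes. This is the case $r=1$.

Assume \eqref{stage} for some $r\leq n-2$, and put $c_I=0$ for the sets $I$ that do not occur. Since $q\in I_q^{r+2}(F)$,
\[
0=\kappa_{r+1}(q)=\sum_{|I|=r}c_I\dlog b_I .
\]
Apply Theorem \ref{criterion}, identifying the elements of $\Lambda_m$ with the subsets $T$ of $[m]$. We obtain $z_I,x_{T,J}\in F$ with
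\begin{equation}\label{step}
\sum_{|I|=r}(c_I+z_I^2+z_I)\,\epsilon_I=\sum_{T\neq\emptyset}\ \sum_{|J|=r-1}b^Tx_{T,J}^2\sum_{i\in T\setminus J}\epsilon_{J\cup\{i\}} .
\end{equation}
For each pair $(T,J)$ consider the element
\[
g_{T,J}=\big(\langle b^{T\cap A}\rangle+\langle b^{T\cap B}\rangle\big)\,y_J=\langle b^{T\cap A}\rangle\,\pf{b^T}\,y_J
\]
of $W(F)$. The second expression shows that $g_{T,J}[1,b^Tx_{T,J}^2]=0$. By \eqref{expand}, the first expression equals $\sum_Sy_{J\cup S}$, where $S$ runs over the nonempty subsets of $T\setminus J$ that are contained in $A$ or in $B$. The terms with $|S|=1$ add up to $\sum_{i\in T\setminus J}y_{J\cup\{i\}}$. In every other term, $J\cup S$ has at least $r+1$ elements and belongs to $\I_{r-1}$.

Add the zero class $\sum_{T,J}g_{T,J}[1,b^Tx_{T,J}^2]$ to \eqref{stage}, and collect terms using the additivity of $[1,-]$. By \eqref{step}, the term indexed by a set $I$ with $r$ elements becomes $y_I[1,z_I^2+z_I]=0$. What remains is \eqref{stage} for $r+1$.
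\end{proof}

\begin{theorem}\label{upper}
Let $\chr(k)=2$, $n\geq 3$ and $h=\lceil m/2\rceil$. Then
\[
\Pf_k(n,2m)\ \leq\ \#\{I\in\I_{n-3}:|I|\geq n-1\}\ \leq\ \min\{2^m,\ 2^{h+1}(h+1)^{n-3}\}.
\]
\end{theorem}

\begin{proof}
Let $\mathcal J=\{I\in\I_{n-3}:|I|\geq n-1\}$. For $I\in\mathcal J$ let $J$ be the set of the $n-2$ smallest elements of $I$, and put
\[
\beta_I=y_J\,\pf{b^{I\setminus J}}=\sum_{J\subsetneq I'\subset I}y_{I'} .
\]
This is an $(n-1)$-fold bilinear Pfister form, and every $I'$ in the sum belongs to $\mathcal J$. By induction on $|I|$, each $y_I$ with $I\in\mathcal J$ is a sum of forms $\beta_{I'}$ with $I'\in\mathcal J$. Substitute this in Proposition \ref{normal} and collect terms. We get
\[
q=\sum_{I\in\mathcal J}\beta_I[1,c'_I],
\]
a sum of $\#\mathcal J$ quadratic $n$-fold Pfister forms.

Clearly $\#\mathcal J\leq 2^m$. Each of $A$ and $B$ has at most $2^h$ subsets, of which at most $(h+1)^{n-3}$ have $n-3$ or fewer elements. So $\#\mathcal J\leq 2\cdot 2^h(h+1)^{n-3}$.
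\end{proof}

Chapman and McKinnie \cite{CM} bound the symbol length of $\HH^n_2(F)$ in terms of $u$-invariants of $F$. Proposition \ref{normal} gives a bound that depends only on the form.

\begin{corollary}
If $n\geq 3$ and $q\in I^n_q(F)$ has dimension $2m$, then $\kappa_n(q)$ is a sum of at most $\binom{m-1}{n-1}$ symbols.
\end{corollary}

\begin{proof}
Scaling $q$ does not change $\kappa_n(q)$, so assume $b_m=1$. By Proposition \ref{normal}, $\kappa_n(q)=\sum_{|I|=n-1}c_I\dlog b_I$. The terms with $m\in I$ vanish.
\end{proof}

The finiteness problem is closely tied to the existence of a generic form of given dimension in $I^n$; see \cite{BG}. Our proof constructs one in the following sense.

\begin{corollary}
For $n\geq 3$ and $m\geq 1$ there is a smooth, geometrically irreducible affine $\F_2$-variety $Y$ carrying a nondegenerate quadratic form $Q$ of rank $2m$ with the following property. For every field $F$ of characteristic $2$, the specializations of $Q$ at the points of $Y(F)$ are, up to isometry, exactly the forms of dimension $2m$ in $I^n_q(F)$.
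\end{corollary}

\begin{proof}
Let $Y_1$ have coordinates $a_i$, $b_i^{\pm1}$ and $z$, subject to $\sum a_i=z^2+z$. Let $Q$ be the orthogonal sum of the forms $b_i[1,a_i]$. Suppose that $Y_r$ has been constructed and that the $c_I$ of \eqref{stage} are regular functions on it. Let $Y_{r+1}\to Y_r$ be the scheme $X(\sum_{|I|=r}c_I\epsilon_I,b)$. The proof of Proposition \ref{normal} gives the next coefficients as regular functions on $Y_{r+1}$.

Take $Y=Y_{n-1}$. It is smooth and geometrically irreducible by Theorem \ref{generic}. At each of its points \eqref{stage} holds with $r=n-1$, so the specialization lies in $I^n_q$. Conversely, the proof of Proposition \ref{normal} lifts every form of dimension $2m$ in $I^n_q(F)$ to a point of $Y(F)$.
\end{proof}

\begin{corollary}\label{dyadic}
Given $n$, $d$ and $e\geq1$, there is a constant $C$ with the following property. Let $K$ be a field of characteristic $0$, complete for a normalized discrete valuation $v$ with $v(2)=e$. Then every form of dimension $d$ in $I^n(K)$ has $n$-Pfister number at most $C$.
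\end{corollary}

\begin{proof}
Write $k_j$ for the $j$-th Milnor $K$-group modulo $2$. For $K$ as in the statement, let $\pi$ be a uniformizer and $\overline K$ the residue field. By Kato's theorem (\cite{K1}; see also \cite{CT}), $k_j(K)$ has a filtration $U^0\supset\cdots\supset U^{2e+1}=0$. Here $U^0=k_j(K)$, and for $i>0$ the group $U^i$ is generated by the symbols whose first entry is $1$ modulo $\pi^i$. The quotients are
\[
U^i/U^{i+1}\cong
\begin{cases}
k_j(\overline K)\oplus k_{j-1}(\overline K)\ \subset\ \Omega^j_{\overline K}\oplus\Omega^{j-1}_{\overline K}&i=0,\\
\Omega^{j-1}_{\overline K}&0<i<2e,\ i\text{ odd},\\
d\Omega^{j-1}_{\overline K}\oplus d\Omega^{j-2}_{\overline K}&0<i<2e,\ i\text{ even},\\
\HH^j_2(\overline K)\oplus\HH^{j-1}_2(\overline K)&i=2e.
\end{cases}
\]
The isomorphisms are given by explicit symbols in $\pi$ and lifts of elements of $\overline K$, by the same formulas for every $K$.

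Suppose there is a sequence $(K_\nu,q_\nu)$ as in the statement whose Pfister numbers tend to infinity. Let $K^*$ and $q$ be the ultraproducts of the $K_\nu$ and the $q_\nu$ along a nonprincipal ultrafilter $\mathcal U$. We claim that for every $j\geq1$ the natural map
\begin{equation}\label{ultra}
k_j(K^*)\to\textstyle\prod_{\mathcal U}k_j(K_\nu)
\end{equation}
is injective.

Divide the value group of $K^*$ by its convex subgroup $\Z$. This gives a henselian valuation with divisible value group. Its residue field $K$ has characteristic $0$ and is complete for a discrete valuation with $v(2)=e$, and $\overline K=\prod_{\mathcal U}\overline K_\nu$. Lifting units defines a surjection $k_j(K)\to k_j(K^*)$. Its composite with \eqref{ultra} respects the filtrations, and induces the natural maps on the quotients listed above. So it is enough to check that
\[
\Omega^i_{\overline K}\to\textstyle\prod_{\mathcal U}\Omega^i_{\overline K_\nu}\qquad\text{and}\qquad\HH^i_2(\overline K)\to\textstyle\prod_{\mathcal U}\HH^i_2(\overline K_\nu)
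\]
are injective. Both follow from \L o\'s's theorem. For the first map, the $2$-independence of a finite set is a first-order condition. For the second, the vanishing of a given sum of symbols is a first-order condition, by Theorem \ref{criterion} if $i\geq 2$ and by definition if $i=1$. This proves the claim.

Now suppose $q\in I^j(K^*)$ with $1\le j<n$. Choose $\sigma\in k_j(K^*)$ mapping to the class of $q$ in $I^j/I^{j+1}$. We have $q_\nu\in I^{j+1}(K_\nu)$, and $k_j(K_\nu)\cong I^j(K_\nu)/I^{j+1}(K_\nu)$ by \cite{OVV}. So $\sigma$ lies in the kernel of \eqref{ultra}, whence $\sigma=0$ and $q\in I^{j+1}(K^*)$. Thus $q\in I^n(K^*)$, and $q$ has a finite Pfister number $N$. By \L o\'s's theorem infinitely many $q_\nu$ have Pfister number at most $N$, a contradiction.
\end{proof}

\section{Lower bounds on Pfister numbers}\label{s6}

For $n=3$ the argument below is that of \cite{BRV}, whose results on spin groups were carried over to characteristic $2$ by Totaro \cite{T}. Residues allow us to treat larger $n$. We need two known results.
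\begin{enumerate}
\item[(a)] Let $D$ be a central division $F$-algebra of prime power degree, and let $K$ be the function field of its Severi--Brauer variety. If $F\subset E\subset K$ and $E$ splits $D$, then $\trdeg_FE=\deg D-1$. This is Karpenko's incompressibility theorem \cite{Kar}; see also \cite[Theorem 2.1]{KM}.
\item[(b)] Let $E$ be a field of characteristic $p$ with a discrete valuation, a uniformizer $t$ and residue field $\overline E$. Let $F\subset E$ be a subfield on which the valuation is trivial, and let $\alpha\in\HH^j_p(F)$. If $\alpha\wedge\dlog t=0$ over $E$, then $\alpha=0$ over $\overline E$. Indeed $\alpha_{\overline E}$ is the second residue of $\alpha\wedge\dlog t$ over the completion of $E$ (\cite[Theorem 2.5]{I1}; see \cite[\S4]{M}).
\end{enumerate}

\begin{theorem}\label{lower}
If $\chr(k)=2$, $n\geq 3$ and $m\geq 2$, then
\[
\Pf_k(n,2^{n-2}m)>\frac{2^{m/2}-2^{n-3}m-1}{2^{n-1}-1}.
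\]
\end{theorem}

\begin{proof}
Let $F=k(a_1,b_1,\ldots,a_{m-1},b_{m-1})$ be a rational function field. The generic symbol algebra $D=\bigotimes_i[a_i,b_i)$ is a division algebra of degree $2^{m-1}$; see \cite[\S5]{M}. Let $K$ be the function field of its Severi--Brauer variety. Take further indeterminates $t=(t_1,\ldots,t_{n-3})$, and define a form over $F(t)$ by
\[
q=\pf{t_1}\cdots\pf{t_{n-3}}\otimes\big([1,\textstyle\sum a_i]\perp b_1[1,a_1]\perp\cdots\perp b_{m-1}[1,a_{m-1}]\big).
\]
It has dimension $2^{n-2}m$ and lies in $I^{n-1}_q(F(t))$, with
\begin{equation}\label{inv}
\kappa_{n-1}(q)=[D]\wedge\dlog t_1\wedge\cdots\wedge\dlog t_{n-3}.
\end{equation}
Since $K$ splits $D$, we have $q\in I^n_q(K(t))$. Write $q=\pi_1+\cdots+\pi_N$ over $K(t)$, with $n$-fold Pfister forms $\pi_i$.

Let $E_0\subset K(t)$ be generated over $F(t)$ by the $nN$ entries of the $\pi_i$. Each of $q,\pi_1,\ldots,\pi_N$ has an orthogonal summand $[1,c]$, and in the Witt group these summands combine into one. So over $E_0$ the class $q+\sum\pi_i$ is represented by a form of dimension $2r$, where
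\[
r=2^{n-3}m+(2^{n-1}-1)N .
\]
This form is hyperbolic over $K(t)$. Its variety of totally isotropic subspaces of dimension $r$ has dimension $r(r-1)/2$. Hence the form is already hyperbolic over a field $E$ with $E_0\subset E\subset K(t)$ and
\[
\trdeg_{F(t)}E\leq nN+\frac{r(r-1)}2\leq\frac{r(r+1)}2-1 .
\]
The last inequality uses $n\leq 2^{n-1}-1$. Over $E$ we have $q\in I^n_q(E)$, so the class \eqref{inv} vanishes over $E$.

If $n>3$, restrict the $t_{n-3}$-adic valuation of $K(t)$ to $E$. It has uniformizer $t_{n-3}$, and its residue field lies between $F(t_1,\ldots,t_{n-4})$ and $K(t_1,\ldots,t_{n-4})$. The transcendence degree of the residue field over the former is at most $\trdeg_{F(t)}E$. Apply (b), and repeat with $t_{n-4},\ldots,t_1$. For every $n\geq 3$ we arrive at a field between $F$ and $K$ which splits $D$ and has transcendence degree at most $r(r+1)/2-1$ over $F$.

By (a), $r(r+1)/2\geq 2^{m-1}$. Hence $r+1>2^{m/2}$, which is the asserted inequality for $N$.
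\end{proof}

\begin{corollary}\label{three}
If $\chr(k)=2$ and $m\geq 2$ then
\[
\frac{2^{m/2}-m-1}{3}<\Pf_k(3,2m)\leq 2^{\lceil m/2\rceil}+2^{\lfloor m/2\rfloor}-m-2 .
\]
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{lower}. For $n=3$, the sets counted in Theorem \ref{upper} are the subsets of $A$ and the subsets of $B$ with at least two elements.
\end{proof}

\begin{remark}
Adding hyperbolic planes shows that $\Pf_k(n,d)$ is nondecreasing in $d$. So for fixed $n\geq 3$ and large $d$, it lies between positive constant multiples of $2^{d/2^{n-1}}$ and of $d^{\,n-3}2^{d/4}$. We have not determined the exact rate of exponential growth for $n\geq 4$.
\end{remark}

\end{document}
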